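\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{dfn}[theorem]{Definition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{maintheorem}{MAIN THEOREM}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\eps}{\varepsilon}
\newcommand{\fd}{\mathsf{d}}

\begin{document}
\title[The Ambrose conjecture for bounded curvature]{Graph selectors and the Ambrose conjecture for manifolds of bounded curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Ambrose conjecture, in every dimension, for metrics whose curvature is only assumed to be locally bounded. This covers all $C^2$ and $C^{1,1}$ metrics and all manifolds with two-sided curvature bounds in the sense of Alexandrov, and it extends the recent solution of the smooth case by Lytchak and Petrunin. The proof uses graph selectors of Legendrian submanifolds. For smooth manifolds we deduce a stability theorem that needs no control on derivatives of the curvature.
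\end{abstract}

\maketitle

\section{Introduction}

Consider complete connected Riemannian manifolds $(M_1,g_1)$, $(M_2,g_2)$ of dimension $n\ge2$, and a linear isometry $L:T_{p_1}M_1\to T_{p_2}M_2$. Put $e_1=\exp_{p_1}$ and $e_2=\exp_{p_2}\circ L$. For $v\in T_{p_1}M_1$, write $\Pi_{j,v}$ for parallel transport along the geodesic $t\mapsto e_j(tv)$, $0\le t\le1$.

\begin{dfn}
The curvature tensors $\Rm_1$, $\Rm_2$ are \textbf{$L$-related at $v$} if
$\Pi_{1,v}^*\Rm_1=L^*\Pi_{2,v}^*\Rm_2$.
\end{dfn}

If this holds for all $v$, the Jacobi equation gives $e_1^*g_1=e_2^*g_2$, so $e_2\circ e_1^{-1}$ is an isometry near $p_1$. This is Cartan's theorem. W.~Ambrose \cite{Am} obtained a global isometry from the analogous hypothesis along broken geodesics, and asked whether the breaks are needed.

\begin{conjecture}[\textsc{Ambrose Conjecture}]
If $M_1$ and $M_2$ are simply connected and their curvature tensors are $L$-related at every $v$, then $L$ is the differential of an isometry $M_1\to M_2$.
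\end{conjecture}

For surfaces this was proved by J.~Hebda \cite{He87,He94} and J.~Itoh \cite{It}, and for generic metrics by Hebda \cite{He10}. P.~Angulo \cite{An} proved it for his class of sutured manifolds, and showed that a generic metric on a $3$-manifold is sutured. Very recently A.~Lytchak and A.~Petrunin \cite{LP} presented a proof for all smooth metrics, under the hypothesis $e_1^*g_1=e_2^*g_2$.

The conjecture involves only two derivatives of the metric, but the proof in \cite{LP} uses more: its decisive estimate contains a Lipschitz constant of the curvature. We show that not even continuity of the curvature is needed.

\begin{dfn}\label{dfn: bounded}
A Riemannian metric on a smooth manifold has \textbf{locally bounded curvature} if it is $C^1$, its first derivatives in coordinates are locally log-Lipschitz, and its distributional curvature tensor is locally bounded.
\end{dfn}

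Every $C^{1,1}$ metric is of this kind. So is every manifold without boundary whose curvature is locally bounded above and below in the sense of Alexandrov (see section \ref{section: notation}). The exponential map of such a metric is locally Lipschitz, and pulls null sets back to null sets (Lemmas \ref{lem: basic} and \ref{lem: structure}). Thus both hypotheses below make sense.

\begin{maintheorem}\label{main: ambrose}
Let $M_1$, $M_2$ be complete connected manifolds of locally bounded curvature, with $M_1$ simply connected. Assume one of the following:
\begin{enumerate}
\item[(i)] the curvature tensors are $L$-related at almost every $v$;
\item[(ii)] $e_1^*g_1=e_2^*g_2$ almost everywhere.
\end{enumerate}
Then there is a Riemannian covering $F:M_1\to M_2$ with $F\circ e_1=e_2$. If $M_2$ is also simply connected, $F$ is an isometry with differential $L$ at $p_1$.
\end{maintheorem}

On the H\"older scale, $C^{1,1}$ is the lowest regularity for which the problem can be posed for all metrics: for $\alpha<1$, a geodesic of a $C^{1,\alpha}$ metric need not be determined by its initial velocity \cite{Ha}.

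Manifolds of bounded curvature are the limits in the Cheeger--Gromov compactness theorem. Because of this, Main Theorem \ref{main: ambrose} has a consequence for smooth metrics.

\begin{maintheorem}\label{main: stability}
Given $n$ and $d_0,i_0,\eps>0$, there are $R,\delta>0$ with the following property. Let $M_1$, $M_2$ be closed simply connected smooth Riemannian $n$-manifolds with $|\sec|\le1$, diameter at most $d_0$ and injectivity radius at least $i_0$. If
\[
\int_{|v|\le R}|e_1^*g_1-e_2^*g_2|\,dv\le\delta,
\]
then there is a $(1+\eps)$-bi-Lipschitz diffeomorphism $F:M_1\to M_2$ such that $d(F(e_1(v)),e_2(v))\le\eps$ for $|v|\le d_0$.
\end{maintheorem}

As in \cite{LP}, we roll $M_1$ on $M_2$ and reduce the problem to one about connections. We must show that rolling along an arbitrary path from $p_1$ ends in a position that is also reached along a geodesic. Our argument for this is different, and does not use the smooth case. To the action of a geodesic we add a large penalty, which measures how far its rolling ends from a given position. The result is a multivalued function. Using a theorem of Chekanov \cite{Chek}, we show that it has a Lipschitz branch, or \emph{graph selector}. Along any rolling this branch obeys a bound that does not depend on the size of the penalty, and this gives the claim.

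Graph selectors are due to Sikorav and Chaperon \cite{Chap}; see also \cite{PPS}. They are combined with convex Hamiltonians in \cite{PPS,Ar}, and constructed for Lipschitz Lagrangians in \cite{AOS}. The sets we need are less regular than Lipschitz.

The paper is organized as follows. Section \ref{section: notation} collects basic estimates. Section \ref{section: rolling} studies the rolling map. In section \ref{section: selectors} we show that graph selectors survive certain rough isotopies. Section \ref{section: lifting} proves the theorem on connections, and section \ref{section: proofs} deduces the main theorems.

\section{Notation and basic estimates}\label{section: notation}

Let $m(r)=r\log(3+1/r)$, with $m(0)=0$. This function is increasing and subadditive, $m(r)\ge r$, and $m(r^2)=o(r)$ as $r\to0$. A map is \emph{log-Lipschitz} if it has modulus of continuity $Cm$. By Osgood's criterion, differential equations with log-Lipschitz coefficients have unique solutions.

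Throughout, $(M,g)$ is a complete connected manifold of locally bounded curvature, and $p\in M$. We identify $T_pM$ isometrically with $\RR^n$, and $B_R$ is its closed ball of radius $R$. For the geodesic $\gamma_v$ with initial velocity $v$ we write
\[
x(v)=\gamma_v(1),\qquad \xi(v)=g(\gamma_v'(1),\cdot),\qquad E(v):\RR^n\to T_{x(v)}M,
\]
where $E(v)$ is parallel transport along $\gamma_v$. Note that $|\xi(v)|=|v|$.

When two points are compared, $\Delta$ denotes the value of a quantity at the second minus its value at the first. Quantities without $\Delta$ are evaluated at the first. Differences are taken in coordinates, over closed coordinate balls. Constants are uniform on compact sets.

\subsection{Alexandrov curvature bounds}
By Nikolaev's theorem (see \cite{BN}, and \cite{KL} for a summary), a manifold with two-sided Alexandrov curvature bounds has a $C^3$ atlas of harmonic coordinates. In these coordinates the metric is $W^{2,q}_{loc}$ for all $q<\infty$, and its curvature tensor is locally bounded. We recall why its first derivatives are log-Lipschitz.

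Let $f$ be a component of $g$ multiplied by a cut-off function. The formula for the Ricci tensor in harmonic coordinates shows that $g^{ab}\partial_a\partial_bf$ is bounded. If $G$ is the fundamental solution of $g^{ab}(x_0)\partial_a\partial_b$, then $\nabla f=\nabla G*f_1$, where
\[
|f_1(y)|\le C+C|y-x_0|\,|D^2f(y)|.
\]
Let $|x-x_0|=r$, and use $D^2f\in L^q$ with $q>n$. The region $|y-x_0|\le2r$ contributes $O(r)$ to $\nabla f(x)-\nabla f(x_0)$. Outside it, the two kernels differ by $O(r|y-x_0|^{-n})$, which contributes $O(m(r))$. So Definition \ref{dfn: bounded} holds in any smooth structure compatible with the $C^3$ atlas.

\subsection{Smoothing}\label{subsection: smoothing}
In coordinates, $\Rm$ is the sum of a continuous function of $(g,\partial g)$ and of $\mathcal S(g)$, where $\mathcal S$ is a linear second order operator with constant coefficients. Up to first order terms, $\mathcal S$ commutes with changes of coordinates and with multiplication by smooth functions. This has two consequences.

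First, gluing $g$ to a smooth metric by a cut-off function preserves Definition \ref{dfn: bounded}. By doubling a large compact domain, we may therefore assume that $M$ is closed whenever only a bounded part of it is involved.

Second, a partition of unity and mollification give smooth metrics $g^i\to g$ in $C^1_{loc}$, whose curvature tensors are locally uniformly bounded and converge to $\Rm$ almost everywhere. After a small smooth correction, $g^i=g$ at $p$. A superscript $i$ will refer to $g^i$.

\begin{lem}\label{lem: basic}
The following hold on each ball $B_R$, for $i$ large.
\begin{enumerate}
\item The maps $E^i$ are uniformly Lipschitz and converge uniformly to $E$.
\item The map $v\mapsto(x(v),\xi(v))\in T^*M$ is a bi-Lipschitz embedding.
\item $\Delta|v|^2=2\xi(\Delta x)+O(|\Delta v|^2)$.
\item For some $\rho>0$, the map $x$ is injective on $B_\rho$, and each $x^i$ is a smooth embedding of $B_\rho$.
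\end{enumerate}
Moreover, parallel transports along two short Lipschitz paths with the same endpoints and of length at most $\ell$ differ by $O(\ell^2)$.
\end{lem}

\begin{proof}
Assume $M$ closed. The Christoffel symbols converge uniformly and the limit equations have unique solutions. Hence geodesics and parallel transports converge, and it suffices to prove the estimates for $g^i$ with uniform constants.

The curvature bound controls Jacobi fields and their covariant derivatives, forwards and backwards in time. It also controls the covariant derivative of a parallel frame across a family of geodesics. As the Christoffel symbols are bounded, this gives (1) and (2). Integrating the Gauss lemma $d|v|^2=2\xi^i(dx^i)$ along a segment gives (3). The same Jacobi estimates give $dx^i_v=dx^i_0+O(|v|)$ in a chart, which implies (4). For the last statement, cone off the two paths in a chart. The cone has area $O(\ell^2)$, and the holonomy is bounded by a constant times this area.
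\end{proof}

\section{The rolling map}\label{section: rolling}

\subsection{Jacobi matrices}
Call a $C^{1,1}$ map $J:[0,1]\to\RR^{n\times n}$ a \emph{Jacobi matrix} if $J(0)=0$, $J'(0)=I$, $J^\top J'$ is symmetric, and $|J''w|\le C|Jw|$ almost everywhere, for some $C$ and all $w\in\RR^n$. The passage across conjugate points in the next lemma follows \cite[section 3]{LP}.

\begin{lem}\label{lem: jacobi}
A Jacobi matrix is invertible except at finitely many times. Two Jacobi matrices with $J_1^\top J_1=J_2^\top J_2$ are equal.
\end{lem}

\begin{proof}
Let $W=\ker J(t_*)$. By Gronwall's inequality, $J'(t_*)$ is injective on $W$. By symmetry of $J^\top J'$, the space $J'(t_*)W$ is orthogonal to the image of $J(t_*)$. Thus
\begin{equation}\label{eq: span}
\RR^n=J(t_*)W^\perp\oplus J'(t_*)W.
\end{equation}
The map equal to $J(t)$ on $W^\perp$ and to $J(t)/(t-t_*)$ on $W$ therefore has an invertible limit as $t\to t_*$. So singular times are isolated.

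Between singular times, $O=J_2J_1^{-1}$ is orthogonal. Since $J^\top J'=\frac12(J^\top J)'$ for a Jacobi matrix,
\[
0=J_2^\top J_2'-J_1^\top J_1'=J_1^\top O^\top O'J_1 .
\]
Hence $O$ is locally constant. At a singular time, its values on the two sides both send $J_1$ to $J_2$ and $J_1'$ to $J_2'$, so they agree by \eqref{eq: span}. The initial conditions give $O=I$.
\end{proof}

On the linear frame bundle of $M$, let $\theta$ be the solder form, which is smooth, and $\omega$ the connection form, which is continuous. Their pullbacks by the locally Lipschitz map $\mathcal E(t,v)=E(tv)$ have the form
\[
\mathcal E^*\theta=v\,dt+J,\qquad \mathcal E^*\omega=\Omega,
\]
where $J$ and $\Omega$ contain no $dt$, and $\Omega$ takes values in skew-symmetric matrices. We also regard $J(t,v)$ as a matrix. Then $t\,dx_{tv}=E(tv)J(t,v)$, so
\begin{equation}\label{eq: gram}
J^\top J=t^2(\exp_p^*g)_{tv}\quad\text{almost everywhere.}
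\end{equation}
In the next lemma a prime denotes $\partial_t$, and $d_v$ is the exterior derivative in $v$.

\begin{lem}\label{lem: structure}
We have $d_vJ=-\Omega\wedge J$ in the sense of distributions. Preimages of null sets under $\exp_p$ are null. For almost every $v$, $J(\cdot,v)$ agrees almost everywhere with a Jacobi matrix, and
\begin{equation}\label{eq: jacobi}
J''w=\mathcal R(v,Jw)v,
\end{equation}
where $\mathcal R$ is the curvature tensor written in the frame $E(tv)$.
\end{lem}

\begin{proof}
Pullback of smooth forms by Lipschitz maps commutes with the distributional exterior derivative. So the equation $d\theta=-\omega\wedge\theta$ gives
\[
J'w=w+\Omega(w)v,\qquad d_vJ=-\Omega\wedge J.
\]
Next pull back the curvature form $d\omega^i+\omega^i\wedge\omega^i$ by the same map $\mathcal E$. Since $\omega^i\to\omega$ locally uniformly, we obtain
\begin{equation}\label{eq: weak}
\Omega'(w)=\lim_i\mathcal R^i(v,Jw)
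\end{equation}
in the sense of distributions, where $\mathcal R^i$ is $\Rm^i$ written in the frame $E(tv)$. Hence $|\Omega'(w)|\le C|Jw|$ and $|J''w|\le C|Jw|$. Also $J$ and $\Omega$ are $O(t)$. So for almost every $v$, $J(\cdot,v)$ has a $C^{1,1}$ representative with $J(0)=0$ and $J'(0)=I$.

Skew-symmetry of $\Omega$ gives $\langle v,J'w\rangle=\langle v,w\rangle$. Thus $\sum_av^aJ^a=t\sum_av^a\,dv^a$. Applying $d_v$,
\[
0=\sum_a(dv+\Omega v)^a\wedge J^a=\sum_a(J')^a\wedge J^a,
\]
which says that $J^\top J'$ is symmetric. So $J(\cdot,v)$ is a Jacobi matrix for almost every $v$.

By Lemma \ref{lem: jacobi}, $dx$ is invertible almost everywhere. By the area formula, preimages of null sets are null. Therefore $\mathcal R^i\to\mathcal R$ for almost every $(t,v)$, and \eqref{eq: weak} gives \eqref{eq: jacobi} by dominated convergence.
\end{proof}

\subsection{Strongly horizontal lifts}
Let $\pi:Q\to M$ be a smooth fiber bundle. A \emph{log-Lipschitz connection} on $Q$ is a field of horizontal subspaces given in bundle charts $(x,z)$ by $dz=H(x,z)\,dx$, with $H$ locally log-Lipschitz. A Lipschitz path in $M$ has at most one horizontal lift through a given point.

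\begin{dfn}
A locally Lipschitz map $e:T_pM\to Q$ with $\pi\circ e=\exp_p$ is \textbf{strongly horizontal} if, writing locally $e(v)=(x(v),z(v))$,
\begin{equation}\label{eq: strong}
\Delta z=H(x,z)\Delta x+O\big(|\Delta v|^2+m(|\Delta x|)^2\big).
\end{equation}
\end{dfn}

This condition does not depend on the charts, and it implies that $t\mapsto e(tv)$ is a horizontal lift of $\gamma_v$. If $H$ is locally Lipschitz, it is equivalent to $dz=H\,dx$ almost everywhere, by integration along segments.

For two manifolds $M_1$, $M_2$ of locally bounded curvature, let $Q\to M_1$ be the bundle of triples $(x_1,x_2,A)$ with $A:T_{x_1}M_1\to T_{x_2}M_2$ linear. A curve is horizontal for the \emph{rolling connection} if
\begin{equation}\label{eq: rolling}
\dot x_2=A\dot x_1,\qquad \dot A=A\,\Gamma_1(\dot x_1)-\Gamma_2(A\dot x_1)\,A,
\end{equation}
where $\Gamma_j$ is the matrix of Christoffel forms of $g_j$. The second equation says that $A$ is parallel. This connection is log-Lipschitz. We identify both tangent spaces $T_{p_j}M_j$ with $\RR^n$ so that $L$ is the identity.

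\begin{prop}\label{prop: rolling}
Under hypothesis (i) or (ii) of Main Theorem \ref{main: ambrose}, the map $e=(e_1,e_2,A)$, with $A=E_2E_1^{-1}$, is strongly horizontal.
\end{prop}

\begin{proof}
We have $J_1=J_2=:J$ almost everywhere. In case (i) this follows from \eqref{eq: jacobi}, and in case (ii) from \eqref{eq: gram} and Lemma \ref{lem: jacobi}. Lemma \ref{lem: structure} then gives $(\Omega_1-\Omega_2)\wedge J=0$. So at almost every point the trilinear form $\langle(\Omega_1-\Omega_2)(J^{-1}a)b,c\rangle$ is symmetric in $a,b$ and skew in $b,c$. Such a form vanishes, so $\Omega_1=\Omega_2$.

These two equalities say that $de_2=A\,de_1$ and that $A$ is parallel, almost everywhere. Hence \eqref{eq: rolling} holds along almost every segment of $\RR^n$. It then holds along every segment, because its coefficients are continuous and the derivatives of $e$ along nearby parallel segments converge weakly.

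Integrate along a short segment $[v,v+\Delta v]$. Since $A$ is Lipschitz,
\begin{equation}\label{eq: first component}
\Delta e_2=A\,\Delta e_1+O(|\Delta v|^2).
\end{equation}
Also $A+\Delta A=\Pi_2A\Pi_1^{-1}$, where $\Pi_j$ is parallel transport along the image of the segment by $e_j$. By Lemma \ref{lem: basic}, we may replace this image by a straight coordinate segment, with error $O(|\Delta v|^2)$. Thus
\[
\Pi_j=I-\Gamma_j(\Delta e_j)+O\big(|\Delta v|^2+m(|\Delta e_j|)^2\big).
\]
By \eqref{eq: first component}, $m(|\Delta e_2|)\le Cm(|\Delta e_1|)+C|\Delta v|$. Substituting gives \eqref{eq: strong} for the component $A$.
\end{proof}

\section{Graph selectors}\label{section: selectors}

Let $Y$ be a closed connected manifold. The jet space $J^1Y=T^*Y\times\RR$ has points $(y,\eta,u)$ and contact form $du-\eta\,dy$. We write $j^1f=\{(y,df(y),f(y))\}$. The \emph{front} of a subset of $J^1Y$ is its projection to $Y\times\RR$. We use the following known result.

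\begin{theorem}[Chekanov, Chaperon, Sikorav]\label{thm: chekanov}
Let $\Lambda_s$, $0\le s\le1$, be a smooth isotopy of closed embedded Legendrian submanifolds of $J^1Y$, with $\Lambda_0=j^1f$. Then there are Lipschitz functions $\phi_s:Y\to\RR$, jointly continuous in $(s,y)$, such that the graph of $\phi_s$ lies in the front of $\Lambda_s$.
\end{theorem}

Indeed, the $\Lambda_s$ have a smooth family of generating functions quadratic at infinity (\cite{Chek}; see also \cite[section 5]{CN}), and $\phi_s(y)$ is the minimax critical value on the fiber over $y$ (\cite{Chap}; see also \cite[section 2]{PPS}). Piecewise smooth isotopies are covered after a reparametrization.

Fix $y_0\in Y$ and $a\in\RR$, and let $\Sigma=T^*_{y_0}Y\times\{a\}$.

\begin{dfn}
A closed smooth Legendrian submanifold is \textbf{admissible} if it is joined to some $j^1f$ with $f(y_0)<a$ by an isotopy of embedded Legendrians disjoint from $\Sigma$. A compact set $K\subset J^1Y$ is \textbf{approximable} if each of its neighborhoods contains an admissible Legendrian.
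\end{dfn}

\begin{lem}\label{lem: selector}
If $K$ is approximable, there is a Lipschitz function $\phi:Y\to\RR$ with $\phi(y_0)\le a$ such that all the sets $K(y)=\{\eta:(y,\eta,\phi(y))\in K\}$ are nonempty, and along every Lipschitz curve $y(t)$
\[
(\phi\circ y)'(t)\le\max_{\eta\in K(y(t))}\eta(y'(t))\quad\text{for almost every }t.
\]
\end{lem}

\begin{proof}
Let $\Lambda$ be admissible, and apply Theorem \ref{thm: chekanov} to its isotopy. We have $\phi_0=f$ and $\phi_s(y_0)\ne a$ for all $s$, so $\phi_1(y_0)<a$. Near a regular value of the projection $\Lambda\to Y$, the set $\Lambda$ is a finite union of graphs $j^1f_l$, and at each point $\phi_1$ equals one of the $f_l$. On $\{\phi_1=f_l\}$ we have $d\phi_1=df_l$ almost everywhere. By Sard's theorem, $(y,d\phi_1(y),\phi_1(y))\in\Lambda$ for almost every $y$.

Do this for admissible Legendrians in shrinking neighborhoods of $K$. The resulting functions $\phi^i$ are uniformly bounded and uniformly Lipschitz, so a subsequence converges uniformly to some $\phi$. Then $\phi(y_0)\le a$ and every $K(y)$ is nonempty.

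Fix $y$ and $\eps>0$. By compactness of $K$, there is a coordinate ball around $y$ on which $d\phi^i$ lies almost everywhere within $\eps$ of $K(y)$, for $i$ large. Integrating and passing to the limit gives
\[
\phi(y+\Delta y)-\phi(y)\le\max_{\eta\in K(y)}\eta(\Delta y)+\eps|\Delta y|
\]
on that ball. The last assertion follows.
\end{proof}

The next lemma replaces the isotopy extension theorem for our rough sets. In it, a dot denotes $\partial_s$.

\begin{lem}\label{lem: isotopy}
Let $P$ be a compact metric space, and let $\iota_s=(y,\eta_s,u_s):P\to J^1Y\setminus\Sigma$, $0\le s\le1$, be maps with $y$ independent of $s$. Suppose that $\iota_s$ and $\partial_s\iota_s$ are continuous on $[0,1]\times P$. Suppose also that any two points of $P$ over the same coordinate ball satisfy, uniformly in $s$,
\begin{equation}\label{eq: whitney}
|\Delta\dot u_s-\dot\eta_s(\Delta y)|\le CD_s^2,\qquad|\Delta\dot\eta_s|\le CD_s,
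\end{equation}
where $D_s=m(|\Delta y|)+|\Delta\eta_s|+|\Delta u_s|$. If $\iota_0(P)$ is approximable, then so is $\iota_1(P)$.
\end{lem}

\begin{proof}
For small $\delta>0$ put $\lambda=\log(3+1/\delta)$ and $\eps=\lambda\delta$. Then $m(r)\le\lambda r+\eps$ for all $r$. The constants below do not depend on $\delta$.

Over each ball of a fixed finite atlas we use the \emph{stretched coordinates} $(\lambda y,\eta,u)$. On a fixed compact neighborhood of $\bigcup_s\iota_s(P)$, the changes between stretched coordinates have bounded first and second derivatives. Euclidean distance in these coordinates is comparable to $d_\lambda=d_{J^1Y}+\lambda d_Y$, for fixed Riemannian distances on $J^1Y$ and $Y$. In particular $D_s\le C(d_\lambda+\eps)$.

Fix $s$ and choose a maximal $\eps$-separated subset of $(\iota_s(P),d_\lambda)$. At its points prescribe the $1$-jet of a function $h$ by
\[
h=\dot u_s,\qquad h_y=\dot\eta_s,\qquad h_\eta=0,\qquad h_u=0.
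\]
On this finite set $D_s\le Cd_\lambda$. So \eqref{eq: whitney} gives Whitney's $C^{1,1}$ compatibility conditions in stretched coordinates, with bounded constants. Apply Whitney's extension theorem \cite[chapter VI]{St} in each chart, glue by a partition of unity on $Y$, and multiply by a fixed cut-off function. We obtain a compactly supported $h$ with the prescribed jets, whose $C^{1,1}$ norm in stretched coordinates is bounded.

The contact vector field $X_h$ has $(y,\eta,u)$-components
\[
\big(-h_\eta,\ h_y+\eta h_u,\ h-\eta\cdot h_\eta\big).
\]
It equals $\partial_s\iota_s$ at the chosen points. Using also \eqref{eq: whitney} and the maximality of the chosen set, we find that in stretched coordinates
\begin{equation}\label{eq: field}
\operatorname{Lip}(X_h)\le C\lambda,\qquad|X_h\circ\iota_s-\partial_s\iota_s|\le C\lambda\eps\quad\text{on }P.
\end{equation}
With a larger $C$, these bounds persist if $h$ is mollified on a small enough scale, and if $s$ is changed slightly. So there are smooth compactly supported Hamiltonians, piecewise constant in $s$, for which \eqref{eq: field} holds for all $s$.

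Choose an admissible $\Lambda$ within $d_\lambda$-distance $\eps$ of $\iota_0(P)$, and move it by the resulting contact isotopy. Consider a trajectory starting within $\eps$ of $\iota_0(q)$. Since $y(q)$ does not move, we can compare the trajectory with $\iota_s(q)$ in a single chart. By \eqref{eq: field} and Gronwall's inequality, their distance at time $s$ is at most
\[
C\eps\exp(C_1\lambda s)=C\,m(\delta)\,(3+1/\delta)^{C_1s},
\]
for as long as this quantity is small. We may take $C_1\ge1$. The bound tends to $0$ with $\delta$, uniformly for $s\le s_1=1/(2C_1)$.

Thus for small $\delta$ the isotopy of $\Lambda$ avoids $\Sigma$ up to time $s_1$, and ends in any prescribed neighborhood of $\iota_{s_1}(P)$. So $\iota_{s_1}(P)$ is approximable. The constant $C_1$ does not depend on the starting time, so finitely many such steps reach $s=1$.
\end{proof}

\section{Lifting paths}\label{section: lifting}

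The following theorem extends \cite[Proposition 2.1]{LP}, where the metric and the connection are smooth.

\begin{theorem}\label{thm: lifting}
Let $M$ be a complete connected manifold of locally bounded curvature, $Q\to M$ a bundle with a log-Lipschitz connection, and $e:T_pM\to Q$ a strongly horizontal map.
\begin{enumerate}
\item Every Lipschitz path of length $\ell$ starting at $p$ has a horizontal lift starting at $e(0)$. This lift ends at $e(v)$ for some $v$ with $|v|\le\ell$.
\item If $M$ is simply connected, there is a $C^1$ horizontal section $\sigma:M\to Q$ with $\sigma\circ\exp_p=e$.
\end{enumerate}
\end{theorem}

\subsection{Reductions}
Fix a path $c$ of length $\ell$ starting at $p$, and put $T=\ell+2$ and $R=\ell+3$. For part (1) we only use $e$ on $B_R$. By section \ref{subsection: smoothing}, we may replace $M$ by a closed manifold containing a neighborhood of the closed metric ball of radius $R$ around $p$.

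Embed $Q$ smoothly in a unit sphere $S^k\subset\RR^{k+1}$, and let $\zeta:B_R\to S^k$ be the composition of $e$ with this embedding. On the compact set $(x,\zeta)(B_R)\subset M\times S^k$, horizontal lifting defines a log-Lipschitz family of linear maps
\[
H(x,z):T_xM\to T_zS^k.
\]
Extend it to a log-Lipschitz family on all of $M\times S^k$. To do so, view $H$ as a matrix using an embedding of $M$, extend its entries by McShane's formula, and compose with the projections onto the tangent spaces. We then have, for a constant $C_0$,
\begin{gather}
\|H(x,z)-H(x,z')\|\le C_0\,m(|z-z'|),\label{eq: H}\\
\Delta\zeta=H(x,\zeta)\Delta x+O\big(|\Delta v|^2+m(|\Delta x|)^2\big)\quad\text{on }B_R.\label{eq: zeta}
\end{gather}

Fix $0<t_0\le\min(1,\rho)$, with $\rho$ as in Lemma \ref{lem: basic}, and put $t_1=t_0+\ell$. Let $S^1=\RR/2R\mathbb Z$, and choose a smooth $b:S^1\to[0,R^2]$ with $b(t)=t^2$ on $[0,T]$. We will apply section \ref{section: selectors} with
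\[
Y=S^1\times M\times S^k,\qquad y_0=(t_0,p,\zeta(0)),\qquad a=-t_0^2/2.
\]

\subsection{The front of the exponential map}
Let
\[
P_-=\{(t,v,z)\in S^1\times B_R\times S^k:|v|^2\le b(t)\}.
\]
On $P_-$ define
\[
y=(t,x(v),z),\qquad\beta=b(t)-|v|^2,\qquad\fd\beta=b'(t)\,dt-2\xi(v)\in T_y^*Y.
\]
Here $\fd\beta$ is just the name of a covector. It plays the role of the differential of $\beta$, seen as a multivalued function on $Y$. Put $\iota_0=(y,-\fd\beta,-\beta)$ on $P_-$.

Let $P_+\subset J^1Y$ be the set $\{0\le u\le C_+,\ |\eta|\le C_+\}$, let $\iota_0$ be the inclusion on $P_+$, and let $P$ be the disjoint union of $P_-$ and $P_+$.

\begin{lem}\label{lem: start}
If $C_+$ is large, then $\iota_0(P)$ is approximable.
\end{lem}

\begin{proof}
We work with the smooth metric $g^i$. Choose $\tau\in(0,1)$ with $2R^2\tau<\rho^2$. Let $\chi$ be smooth and nondecreasing, with $\chi(r)=r$ for $r\le R^2$ and $\chi$ constant for $r\ge2R^2$. Then $f=\chi(d^i(p,\cdot)^2/\tau)$ is a smooth function on $M$.

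Consider the contact flow of $h=-|\eta|^2/4$ on $J^1M$. It moves $(x,\eta)$ along the geodesic with velocity $\eta^\sharp/2$ and increases $u$ at the rate $|\eta|^2/4$. For $\tau\le s\le1$, the flow for time $s-\tau$ takes $j^1f\cap\{u<R^2\}$ to the set of points
\[
\big(\gamma^i_v(s),\ 2(\gamma^i_v)'(s)^\flat,\ s|v|^2\big),\qquad\tau|v|^2<R^2.
\]
The rest of $j^1f$ stays in $\{u\ge R^2\}$. A nonconstant geodesic loop at $p$ has length greater than $\rho$. So throughout this isotopy, every point over $p$ has $u=0$ or $u\ge t_0^2$.

To a Legendrian $\Lambda\subset J^1M$ associate the Legendrian
\[
\big\{\big((t,x,z),\ \eta-b'(t)\,dt,\ u-b(t)\big):(x,\eta,u)\in\Lambda,\ t\in S^1,\ z\in S^k\big\}\subset J^1Y.
\]
Our isotopy becomes an isotopy that starts at $j^1(f-b)$ and avoids $\Sigma$. Since $(f-b)(y_0)=-t_0^2<a$, its endpoint $\Lambda^i$ is admissible.

The $\Lambda^i$ are uniformly bounded, so their parts in $\{u\ge0\}$ lie in $P_+$ if $C_+$ is large. Their parts in $\{u<0\}$ are given by the formula for $\iota_0$ on $\{\beta>0\}$, with $(x^i,\xi^i)$ in place of $(x,\xi)$. These maps converge uniformly to $\iota_0$.
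\end{proof}

\subsection{Adding a penalty}
Given a large number $N$, choose a smooth $\kappa:S^1\to[0,\infty)$, supported in $(0,T)$, such that
\begin{equation}\label{eq: kappa}
\kappa\ge N\ \text{ on }[t_0,t_1],\qquad-\kappa'\ge N\kappa\log(3+\kappa)\ \text{ on }[t_0,T].
\end{equation}
For instance, multiply $\exp(\exp(2N(T-t)))$ by a cut-off function that equals $1$ on $[t_0,t_1]$ and is nonincreasing on $[t_1,T]$. On $P_-$ define
\begin{gather*}
\psi=1-\langle z,\zeta(v)\rangle=\tfrac12|z-\zeta(v)|^2,\qquad w=\kappa(t)\,\psi,\\
\fd w=\kappa'\psi\,dt-\kappa\,\langle z,H(x,\zeta)\,dx\rangle-\kappa\,\langle\zeta,dz\rangle\in T_y^*Y.
\end{gather*}
Let $\iota_s=\iota_0$ on $P_+$. On $P_-$ let $\iota_s=(y,\eta_s,u_s)$, where
\begin{equation}\label{eq: twist}
u_s=\frac{-\beta}{1+s\beta w},\qquad\eta_s=\frac{-\fd\beta+s\beta^2\,\fd w}{(1+s\beta w)^2}.
\end{equation}
Where $\beta>0$ this reads
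\begin{equation}\label{eq: linear}
-\frac1{u_s}=\frac1\beta+sw,\qquad\frac{\eta_s}{u_s^2}=-\frac{\fd\beta}{\beta^2}+s\,\fd w.
\end{equation}
Thus we add the penalty $sw$ to the function $1/\beta$. The rapid decay of $\kappa$ prevents self-intersections:

\begin{lem}\label{lem: injective}
If $N$ is large enough, each $\iota_s$, $0\le s\le1$, is injective on $P_-$.
\end{lem}

\begin{proof}
In this proof the constants do not depend on $N$. Two points with the same image have the same $t$, $x$ and $z$, and we must show that $\Delta v=0$.

Suppose $s\kappa(t)=0$ or $u_s=0$. Since $\kappa'$ vanishes wherever $\kappa$ does, $\iota_s=\iota_0$ at both points, and Lemma \ref{lem: basic}(2) applies. If $0<t\le t_0$, both vectors lie in $B_\rho$, and Lemma \ref{lem: basic}(4) applies. So assume that $t_0<t<T$, $s\kappa(t)>0$, and $\beta>0$ at both points.

Compare the components of $\eta_s/u_s^2$ in \eqref{eq: linear}. The $dz$-components show that $\Delta\zeta$ is a multiple of $z$. Hence
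\[
r:=|\Delta\zeta|=|\Delta\psi|.
\]
The $dt$-components and the $dx$-components give, using \eqref{eq: H},
\begin{equation}\label{eq: components}
2|\Delta(t/\beta^2)|=s|\kappa'|\,r,\qquad2|\Delta(\xi/\beta^2)|\le C_0s\kappa\,m(r).
\end{equation}
On the ball $|\xi|<t$, the map $\xi\mapsto\xi/(t^2-|\xi|^2)^2$ has symmetric differential bounded below by $t^{-4}I$. Therefore
\begin{equation}\label{eq: small}
|\Delta v|\le C|\Delta\xi|\le C\kappa\,m(r).
\end{equation}
It remains to exclude $r>0$.

In that case \eqref{eq: zeta}, with $\Delta x=0$, and \eqref{eq: small} give
\[
r\le C|\Delta v|^2\le C\kappa^2m(r)^2\le C\kappa^2r^{3/2}.
\]
So $1/r\le C\kappa^4$, and
\begin{equation}\label{eq: logs}
\log(3+1/r)\le C\log(3+\kappa).
\end{equation}
On the other hand, as functions of $|v|$, the quantities $t/\beta^2$ and $|v|/\beta^2$ have derivatives $4t|v|/\beta^3$ and $(t^2+3|v|^2)/\beta^3$. The first is at most twice the second, so
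\[
|\Delta(t/\beta^2)|\le2|\Delta(|v|/\beta^2)|\le2|\Delta(\xi/\beta^2)|.
\]
By \eqref{eq: components}, $|\kappa'|r\le2C_0\kappa\,m(r)$. With \eqref{eq: kappa} this gives $N\log(3+\kappa)\le2C_0\log(3+1/r)$, which contradicts \eqref{eq: logs} for $N$ large.
\end{proof}

\begin{lem}\label{lem: end}
If $N$ is large enough, $\iota_1(P)$ is approximable.
\end{lem}

\begin{proof}
By Lemma \ref{lem: start}, it suffices to check the hypotheses of Lemma \ref{lem: isotopy}. Now the constants may depend on $N$.

The only point of $P_-$ over $y_0$ has $v=0$. There $w=0$ and $u_s=-t_0^2$. So $\iota_s(P)$ avoids $\Sigma$.

We check \eqref{eq: whitney} first for two points of $P_-$. Put $\mu=|\Delta v|+m(|\Delta y|)$. By Lemma \ref{lem: basic} and \eqref{eq: zeta},
\begin{equation}\label{eq: taylor}
\Delta\beta=\fd\beta(\Delta y)+O(\mu^2),\qquad\Delta w=\fd w(\Delta y)+O(\mu^2),\qquad|\Delta\fd\beta|\le C\mu.
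\end{equation}
Both $w$ and $\fd w$ are log-Lipschitz functions of $(y,\zeta)$, and $|\Delta\zeta|\le C(|\Delta y|+\mu^2)$. Hence
\begin{equation}\label{eq: w}
|\Delta w|+|\Delta\fd w|\le C\big(m(|\Delta y|)+m(\mu^2)\big)\le C\mu.
\end{equation}
By \eqref{eq: twist}, we have $\dot u_s=G(s,\beta,w)$ and $\dot\eta_s=G_\beta\,\fd\beta+G_w\,\fd w$, for a function $G$ that is smooth on $\{s,\beta,w\ge0\}$. So \eqref{eq: taylor}, \eqref{eq: w} and Taylor's formula give \eqref{eq: whitney} with $\mu$ in place of $D_s$. We must show that $\mu\le CD_s$.

Solving \eqref{eq: twist} gives
\[
\beta=\frac{-u_s}{1+su_sw},\qquad\fd\beta=s\beta^2\,\fd w-(1+s\beta w)^2\eta_s,
\]
and $1+su_sw=(1+s\beta w)^{-1}$ is bounded away from zero. By \eqref{eq: w}, it follows that $|\Delta\fd\beta|\le C(D_s+m(\mu^2))$. Lemma \ref{lem: basic}(2) now gives
\[
\mu\le CD_s+Cm(\mu^2).
\]
Since $m(\mu^2)=o(\mu)$, we obtain $\mu\le2CD_s$ when $\mu$ is below some $\mu_0>0$. For pairs with $\mu\ge\mu_0$, Lemma \ref{lem: injective} and compactness give a positive lower bound for $D_s$, uniform in $s$. This proves \eqref{eq: whitney} on $P_-$.

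On $P_+$ we have $\dot u_s=0$ and $\dot\eta_s=0$, so only pairs with one point in each set remain. At the point of $P_-$,
\[
\dot u_s=u_s^2w,\qquad\dot\eta_s=2u_sw\,\eta_s+u_s^2\,\fd w.
\]
Moreover $|u_s|\le D_s$ there, because $u_s\le0$ on $P_-$ and $u_s\ge0$ on $P_+$. So \eqref{eq: whitney} holds for these pairs too, in either order.
\end{proof}

\subsection{Proof of Theorem \ref{thm: lifting}}

\begin{proof}[Proof of part (1)]
Parametrize $c$ by arc length on $[t_0,t_1]$. Let $z:[t_0,t_1]\to S^k$ solve
\[
z'=H(c,z)\,c',\qquad z(t_0)=\zeta(0),
\]
and put $y(t)=(t,c(t),z(t))$. Take $N\ge2C_0$ large, and let $\phi$ be the function given by Lemmas \ref{lem: selector} and \ref{lem: end} for $K=\iota_1(P)$. On the maximal initial interval where $\phi(y(t))<0$, put $U(t)=-1/\phi(y(t))$. Then $U(t_0)\le2/t_0^2$.

Points of $K$ with $u<0$ come from $P_-$. By Lemma \ref{lem: selector} and \eqref{eq: linear}, for almost every $t$ in this interval there is a point $(t,v,z(t))\in P_-$ over $y(t)$, with $\beta>0$, at which
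\[
U'(t)\le-\frac{\fd\beta(y')}{\beta^2}+\fd w(y').
\]
The first term is nonpositive, since $\fd\beta(y')=2t-2\xi(c')\ge2(t-|v|)$. For the second, put $r=|z-\zeta(v)|$. As $H(x,z)$ takes values orthogonal to $z$,
\[
\fd w(y')=\kappa'\psi+\kappa\big\langle z-\zeta,\,(H(c,z)-H(c,\zeta))\,c'\big\rangle\le\tfrac12\kappa'r^2+C_0\kappa\,r\,m(r).
\]
If $\kappa r\ge1$, then $m(r)\le r\log(3+\kappa)$, and the right side is nonpositive by \eqref{eq: kappa}. If $\kappa r<1$, it is at most $C_0m(2)$. Consequently
\[
U\le C_2:=2/t_0^2+C_0m(2)\,\ell,
\]
and $C_2$ does not depend on $N$. In particular $\phi(y(t))\le-1/C_2$, so the interval is all of $[t_0,t_1]$.

The graph of $\phi$ lies in the front of $K$. So for each $t\in[t_0,t_1]$ there is $v\in B_t$ with $x(v)=c(t)$ and
\[
\tfrac N2|z(t)-\zeta(v)|^2\le w\le U(t)\le C_2.
\]
The curve $z$ does not depend on $N$. Letting $N\to\infty$, we find $v\in B_t$ with $x(v)=c(t)$ and $\zeta(v)=z(t)$. Thus $(c,z)$ stays in the set where $H$ is given by the original connection. Hence $z$ is the horizontal lift of $c$ to $Q$, and it ends in $e(B_{t_0+\ell})$. Finally let $t_0\to0$.
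\end{proof}

\begin{proof}[Proof of part (2)]
By the area formula, there is a point $q\in M$ whose preimage under $\exp_p$ is countable. Two Lipschitz paths from $p$ to $q$ are joined by a Lipschitz homotopy with fixed endpoints. By part (1), the lifts of the paths in this homotopy lie in a compact set. So they are uniformly Lipschitz, and by uniqueness of lifts they vary continuously. Their endpoints lie in the countable set $e(\exp_p^{-1}(q))$, and therefore coincide.

The same holds for two paths from $p$ to any other point: continue both by one path to $q$, and use uniqueness of lifts backwards. So the endpoint of the lift defines a section $\sigma$, and $\sigma\circ\exp_p=e$. The composition of $\sigma$ with any Lipschitz path is horizontal. It follows that $\sigma$ is continuous and has continuous partial derivatives $H(x,\sigma)$ in bundle charts.
\end{proof}

\section{Proofs of the main theorems}\label{section: proofs}

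\begin{proof}[Proof of Main Theorem \ref{main: ambrose}]
By Proposition \ref{prop: rolling} and Theorem \ref{thm: lifting}, the rolling connection has a $C^1$ horizontal section $\sigma(x)=(x,F(x),A_x)$ with $\sigma\circ e_1=e$. Thus $F\circ e_1=e_2$. By \eqref{eq: rolling}, $dF_x=A_x$. Each $A_x$ equals $E_2(v)E_1(v)^{-1}$ for some $v$, so it is a linear isometry, and $A_{p_1}=L$. Hence $F$ is a length-preserving local diffeomorphism. As $M_1$ is complete and $M_2$ is connected, $F$ is a covering.
\end{proof}

\begin{proof}[Proof of Main Theorem \ref{main: stability}]
Otherwise there are counterexamples $(M_1^i,g_1^i)$, $(M_2^i,g_2^i)$ with $R=i$ and $\delta=1/i$. We apply the Cheeger--Gromov compactness theorem \cite{Pe,BN}. After passing to a subsequence, there are closed manifolds $(M_j,g_j)$ with two-sided curvature bounds, and $C^2$ diffeomorphisms $M_j\to M_j^i$ under which $g_j^i\to g_j$ in $C^1$. In particular the $M_j$ are simply connected. Choose orthonormal frames at the base points that correspond under the given linear isometries. We may assume that these frames converge.

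As in Lemma \ref{lem: basic}, the maps $E_j^i$ are locally uniformly Lipschitz and converge locally uniformly to $E_j$. Hence $J_j^i\to J_j$ weakly. By \eqref{eq: gram}, after passing to a further subsequence,
\[
(J_1^i)^\top J_1^i-(J_2^i)^\top J_2^i\to0\quad\text{for almost every }(t,v).
\]
For fixed $v$, the curvature bound makes the sequences $J_j^i(\cdot,v)$ precompact in $C^1$, and their limit points are Jacobi matrices. Lemma \ref{lem: jacobi} therefore shows that $J_1^i(\cdot,v)-J_2^i(\cdot,v)\to0$ for almost every $v$. By dominated convergence, $J_1=J_2$.

So $e_1^*g_1=e_2^*g_2$ almost everywhere, and Main Theorem \ref{main: ambrose} gives an isometry $F:M_1\to M_2$ with $F\circ e_1=e_2$. For $i$ large, the induced $C^1$ diffeomorphism $M_1^i\to M_2^i$ satisfies the conclusion with $\eps/2$. A close smooth approximation satisfies it with $\eps$, which is a contradiction.
\end{proof}

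\section{Further questions}

The proof of Main Theorem \ref{main: stability} gives no rate. It would be interesting to know how $\delta$ depends on $\eps$ when only the sectional curvature is controlled.

We used the curvature bound to make the geodesic flow Lipschitz and to bound holonomy by area. We do not know whether the Ambrose conjecture, suitably formulated, holds for metrics with unique geodesics and unbounded curvature.

Finally, Theorem \ref{thm: lifting} identifies the data carried by different geodesics with the same endpoint, but it constructs no linking curve between them in the sense of \cite{An}. It therefore does not decide which manifolds are strongly sutured.

\begin{thebibliography}{99}

\bibitem{Am} W.~Ambrose, \emph{Parallel translation of Riemannian curvature}, Ann. of Math. (2) \textbf{64} (1956), 337--363.

\bibitem{AOS} L.~Amorim, Y.-G.~Oh and J.~Oliveira dos Santos, \emph{Exact Lagrangian submanifolds, Lagrangian spectral invariants and Aubry--Mather theory}, arXiv:1603.06966.

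\bibitem{An} P.~Angulo Ardoy, \emph{Linking curves, sutured manifolds and the Ambrose conjecture for generic 3-manifolds}, arXiv:1509.02125.

\bibitem{Ar} M.-C.~Arnaud, \emph{On a theorem due to Birkhoff}, arXiv:1004.0028.

\bibitem{BN} V.~N.~Berestovskij and I.~G.~Nikolaev, \emph{Multidimensional generalized Riemannian spaces}, in Geometry IV, Encyclopaedia Math. Sci. 70, Springer, 1993.

\bibitem{Chap} M.~Chaperon, \emph{Lois de conservation et g\'eom\'etrie symplectique}, C. R. Acad. Sci. Paris S\'er. I \textbf{312} (1991), 345--348.

\bibitem{Chek} Yu.~V.~Chekanov, \emph{Critical points of quasi-functions and generating families of Legendrian manifolds}, Funct. Anal. Appl. \textbf{30} (1996), 118--128.

\bibitem{CN} V.~Chernov and S.~Nemirovski, \emph{Legendrian links, causality, and the Low conjecture}, arXiv:0810.5091.

\bibitem{Ha} P.~Hartman, \emph{On the local uniqueness of geodesics}, Amer. J. Math. \textbf{72} (1950), 723--730.

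\bibitem{He87} J.~Hebda, \emph{Parallel translation of curvature along geodesics}, Trans. Amer. Math. Soc. \textbf{299} (1987), 559--572.

\bibitem{He94} J.~Hebda, \emph{Metric structure of cut loci in surfaces and Ambrose's problem}, J. Differential Geom. \textbf{40} (1994), 621--642.

\bibitem{He10} J.~Hebda, \emph{Heterogeneous Riemannian manifolds}, Int. J. Math. Math. Sci. (2010), Art. ID 187232.

\bibitem{It} J.~Itoh, \emph{The length of a cut locus on a surface and Ambrose's problem}, J. Differential Geom. \textbf{43} (1996), 642--651.

\bibitem{KL} V.~Kapovitch and A.~Lytchak, \emph{Remarks on manifolds with two sided curvature bounds}, arXiv:2101.03050.

\bibitem{LP} A.~Lytchak and A.~Petrunin, \emph{A solution to Ambrose's problem}, arXiv:2612.35260.

\bibitem{PPS} G.~P.~Paternain, L.~Polterovich and K.~F.~Siburg, \emph{Boundary rigidity for Lagrangian submanifolds, non-removable intersections, and Aubry--Mather theory}, arXiv:math/0207140.

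\bibitem{Pe} S.~Peters, \emph{Convergence of Riemannian manifolds}, Compositio Math. \textbf{62} (1987), 3--16.

\bibitem{St} E.~M.~Stein, \emph{Singular integrals and differentiability properties of functions}, Princeton University Press, 1970.

\end{thebibliography}

\end{document}
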